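\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[round]{natbib}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Ball}{\mathbb B}
\newcommand{\En}{\mathcal E}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ps}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\clip}{clip}

\begin{document}
\title{Minimax risk bounds and adaptation for optimal transport maps
without regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the estimation of the optimal transport map from a known
distribution on a convex body in $\R^d$, such as the uniform distribution,
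to an unknown distribution on the unit ball, from which $n$ observations
are drawn. Nothing is assumed about the regularity of the target or of the
map. We show that, up to logarithmic factors, the minimax risk under
squared $L^2$ loss is $n^{-1/2}$ for $d\le3$ and $n^{-2/(d+1)}$ for
$d\ge3$, and that the plain plug-in estimator attains it. The same
estimator adapts to piecewise affine potentials: it is minimax, up to
logarithmic factors, over targets with $k$ atoms, simultaneously for all
$k$. The proofs rest on new results about the local structure of the space
of convex potentials. These also show that entropic regularization of
strength $\eps$ moves the potential by $O(\eps\log^2(1/\eps))$ in the
supremum norm, uniformly over discrete targets.
\end{abstract}

\section{Introduction}
Let $\rho$ be a known probability distribution with a density on a convex
body $\Omega\subset\R^d$. For each distribution $\nu$ on the closed unit
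ball $\Ball$ there is a $\rho$-a.e.\ unique gradient of a convex function,
$T_\nu=\nabla\phi_\nu$, that pushes $\rho$ forward to $\nu$ \citep{Bre}.
Our problem is to estimate $T_\nu$ from independent observations
\[
 Y_1,\dots,Y_n\sim\nu .
\]
When $\rho$ is uniform on a cube or a ball, $T_\nu$ is a standard
multivariate version of the quantile function \citep{CGHH,GhS}.

The obvious estimator is the plug-in map $\hat T:=T_{\nu_n}$, where $\nu_n$
is the empirical distribution. Its potential minimizes
\[
 \int\phi\,d\rho+\frac1n\sum_{i=1}^n\phi^*(Y_i)
\]
over all convex functions $\phi$, where $\phi^*$ is the Legendre transform.
Thus $\hat T$ comes from empirical risk minimization under convexity alone,
and it has no tuning parameter. We measure its error by
\[
 \ell^2(S,T):=\int|S-T|^2\,d\rho .
\]

Minimax rates for smooth maps were found by \citet{HR}. Plug-in estimators
were analyzed by \citet{DGS}, \citet{GhS} and \citet{MBNW}, and general
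classes of smooth potentials by \citet{DNP}. For bi-Lipschitz maps and
$d\ge3$ the rate is $n^{-2/d}$. These results need $T_\nu$ to be regular,
whereas $T_\nu$ is discontinuous as soon as the support of $\nu$ is
disconnected. As a first step towards discontinuous maps, \citet{PDN}
obtained the rate $n^{-1/2}$ for a target with finitely many atoms, with
constants that depend on the target.

For a general target, the known bounds come from stability inequalities
\citep{Ber,DM}. The inequality
$\ell^2(T_\nu,T_{\nu'})\le CW_1^{1/3}(\nu,\nu')$ of \citet{DM} gives the rate
$n^{-1/(3d)}$ for $d\ge3$. Improving the exponent cannot take this approach
beyond $n^{-1/d}$. Indeed, rotating two antipodal atoms shows that a bound
$\ell^2\le CW_p^\theta$ forces $\theta\le1$, and $W_p(\nu_n,\nu)$ is at least
of order $n^{-1/d}$ when $\nu$ has a bounded density. To our knowledge the
following questions have remained open. What is the minimax rate when
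nothing is assumed about $\nu$? Does $\hat T$ attain it? How does the rate
for discrete targets depend on the number of atoms?

Throughout, the density $r$ of $\rho$ satisfies
\begin{equation}\label{ass}
 0<c_1\le r\le c_2\ \text{ on }\Omega,\qquad
 r^{1/m}\text{ is concave on $\Omega$ for some }m>0 .
\end{equation}
Uniform distributions and Gaussian distributions restricted to $\Omega$ are
examples. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on
$\Omega,c_1,c_2,m$. The contributions of the paper are as follows.

\begin{enumerate}
\item In Section~\ref{s:risk} we bound the risk of $\hat T$ by the smaller
of two terms. One holds for every $\nu$. The other is parametric in $n$ and
depends only on the number of affine pieces of $\phi_\nu$. The proof is in
Section~\ref{s:proof}.

\item In Section~\ref{s:local} we describe the neighborhood of an arbitrary
convex potential. We bound its linear response to sampling noise, and we
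bound the third derivative of the transport functional in the supremum
norm. No bounds on the Hessian of the potential are needed.

\item In Section~\ref{s:lower} we show that no estimator improves on either
term by more than a logarithmic factor.

\item In Section~\ref{s:ent} we bound the effect of entropic regularization.
It follows that the entropic estimator is also minimax up to logarithmic
factors.
\end{enumerate}

The guiding idea is taken from the work of \citet{GS} on univariate convex
regression. They measure a neighborhood of a convex function by cutting the
domain into pieces on which the function is nearly affine, subtracting the
affine part, and applying one scale-free bound on each piece. Neighborhoods
of piecewise affine functions turn out to be small, which explains
adaptation. We use the same scheme with a Poincar\'e inequality in place of
their covering number bound, and with anisotropic pieces. Two further
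features of our argument are that the risk is written exactly as a bias,
and that this bias is controlled at second order.

Several other ingredients are borrowed. Deriving Poincar\'e inequalities
for transport potentials from log-concavity is due to \citet{DM} and
\citet{Del}, and \citet{LM} glue local inequalities of this kind. Our
pieces are Macbeath regions \citep{BL}. Lemma~\ref{l:mac}(iv) is close to
the volume-sensitive counts of \citet{AAFM}, and its proof uses the
logarithmic Laplace transform as in \citet{Kla}. Lemma~\ref{l:block} is a
discrete partial balayage \citep{GuS}; obstacle problems have also replaced
the Calder\'on--Zygmund decomposition in work on Riesz transforms
\citep{OSS}. Inequality \eqref{dimBL} is a form of the dimensional
Brascamp--Lieb inequality \citep{BGG}.

\section{Risk Analysis of the Plug-in Estimator}\label{s:risk}
For $k\ge2$ let $\Ps_k$ be the set of distributions on $\Ball$ supported on
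at most $k$ points. These are the targets whose potential has at most $k$
affine pieces. Let $\Ps_\infty$ be the set of all distributions on $\Ball$.
Put $\bar d:=\max(d,3)$, $\Lambda:=\log(en)$ and
\[
 \delta=\delta(n,k):=\min\left[n^{-2/(\bar d+1)},\
 n^{-1/2}k^{(\bar d-3)/(2(\bar d-1))}\right].
\]
When $d\le3$ this means $\delta=n^{-1/2}$ for all $k\le\infty$.

\begin{thm}\label{t:main}
For all $n\ge1$, $2\le k\le\infty$ and $\nu\in\Ps_k$,
\[
 \E_\nu\,\ell^2(\hat T,T_\nu)\lesssim\Lambda^{10}\,\delta(n,k).
\]
\end{thm}

Theorem~\ref{t:lower} gives the matching lower bound $\delta(n,k)$.

\begin{remark}[The price of having no regularity]
For $d\ge3$, the rate $n^{-2/d}$ of bi-Lipschitz maps becomes
$n^{-2/(d+1)}$, so dropping all regularity costs one dimension. This
differs from univariate regression, where convexity gives the same rate as
two derivatives. The hardest maps in Section~\ref{s:lower} jump across a
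hyperplane and expand in the directions along it.
\end{remark}

\begin{remark}[Automatic adaptation]
For fixed $k$ the rate is $n^{-1/2}$. The constant does not depend on the
masses of the atoms or on their separation, and $\hat T$ does not use $k$.
For $d\ge4$ the two terms in $\delta$ meet at $k=n^{(d-1)/(d+1)}$.
\end{remark}

\begin{remark}[What is not proved]
We have not optimized the power of $\Lambda$, and we do not know whether a
logarithmic factor is needed. The concavity in \eqref{ass} is used in an
essential way. Source densities that are merely bounded above and below,
and unknown sources, are not covered.
\end{remark}

The proof goes as follows. The risk equals the bias of one linear
functional of $\hat T$. We pass from a very large sample to a sample of size
$n$ by letting the weights of the observations evolve as a martingale. The
bias is then an integral of second derivatives with respect to the weights.
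To bound these we must understand the neighborhood of whichever potential
the martingale has reached, and this is the subject of the next section.

\section{The Local Structure of the Space of Convex
Potentials}\label{s:local}
Fix $0<\eps\le1/2$ and points $y_1,\dots,y_N\in\Ball$, not necessarily
distinct. For $a\in\R^N$ define
\[
 \phi_a(x):=\eps\log\sum_ie^{(x\cdot y_i+a_i)/\eps},\qquad
 \sigma_i(x):=e^{(x\cdot y_i+a_i-\phi_a(x))/\eps},\qquad
 F(a):=\int\phi_a\,d\rho .
\]
The function $\phi_a$ is $1$-Lipschitz in $x$ and jointly convex in $(x,a)$.
The gradient of $F$ is the probability vector $p$ with
$p_i=\int\sigma_i\,d\rho$. The map $a\mapsto p$ is a diffeomorphism from
$\R^N$ modulo constants onto the open simplex. Its inverse $a(p)$ minimizes
$F(a)-\ip{p,a}$, and $\phi_{a(p)}$ is the \emph{entropic potential} of the
distribution $\nu_p$ with mass $p_i$ at $y_i$.

For $u\in\R^N$ write $\bar u(x):=\sum_i\sigma_i(x)u_i$. Let $\Cov_x$ and
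$\kappa_x$ denote covariance and third mixed central moment under the
weights $\sigma(x)$. Differentiation gives
\begin{align}
 F''(u,v)&=\frac1\eps\int\Cov_x(u,v)\,d\rho=:\En(u,v)=\ip{u,Lv},\notag\\
 (Lv)_i&=\frac1\eps\int\sigma_i(v_i-\bar v)\,d\rho,\notag\\
 p_i''(u,v)&=\frac1{\eps^2}\int\sigma_i
 \big[(u_i-\bar u)(v_i-\bar v)-\Cov_x(u,v)\big]d\rho,\label{p2}\\
 F'''(u,v,w)&=\sum_iw_i\,p_i''(u,v)
 =\frac1{\eps^2}\int\kappa_x(u,v,w)\,d\rho.\notag
\end{align}
Since $2\Cov_x(u,v)=\sum_{i,j}\sigma_i\sigma_j(u_i-u_j)(v_i-v_j)$, the matrix
$L$ is the Laplacian of a complete graph with positive weights. We write
$\En(u):=\En(u,u)$ and call it the energy of $u$.

If $p$ is perturbed by $q$, the linear response of $a$ solves $Lv=q$. Our
first theorem says that, when $q$ is sampling noise, $v$ is uniformly small
apart from a term of small energy. It is stated under the conditions
\begin{equation}\label{std}
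 \eps=\delta(n,k),\qquad n^{-12d-7}\le p_i\le\frac1n,\qquad
 \#\{y_1,\dots,y_N\}\le k .
\end{equation}

\begin{thm}\label{t:resp}
Assume \eqref{std}. Let $q$ be a centered Gaussian vector with
$\sum_iq_i=0$ and $\Var\ip{q,f}\le8\sum_ip_i^2f_i^2$ for all $f\in\R^N$. Then
there are random vectors $v',v''$ with $L(v'+v'')=q$ such that
\[
 \E\|v'\|_\infty^2\lesssim\Lambda^5\delta^2,\qquad
 \E\,\En(v'')\lesssim\Lambda^6\delta^2 .
\]
\end{thm}

The second theorem controls the nonlinearity. It does not need \eqref{std}.

\begin{thm}\label{t:third}
Let $x\in\Omega$ and let $g$ solve $Lg=\sigma(x)-p$. Then, for all $u,v$,
\[
 |F'''(g,u,v)|\lesssim\frac{\log(1/\eps)}\eps\,\|u\|_\infty\|v\|_\infty .
\]
\end{thm}

Both proofs use the theorem of \citet{Pre}: if $f(x,s)$ is log-concave in
$(x,s)$, then $\int f(x,s)\,dx$ is log-concave in $s$. By \eqref{ass}, the
density of $\rho$ is log-concave.

\subsection{Proof of Theorem~\ref{t:resp}}
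\subsubsection{A single piece}
For $Q\subset\Omega$, let $u_Q$ be the $\rho$-average of $\bar u$ over $Q$,
and put $\En_Q(u):=\eps^{-1}\int_Q\Var_x(u)\,d\rho$.

\begin{lemma}\label{l:poin}
Let $Q\subset\Omega$ be convex and let $t\ge\eps$. If $0\le\phi_a-l\le t$ on
$Q$ for some affine function $l$, then
\[
 \int_Q\sum_i\sigma_i(u_i-u_Q)^2\,d\rho\le4t\,\En_Q(u).
\]
In particular $|u_{Q'}-u_Q|^2\le4t\,\En(u)/\rho(Q')$ for $Q'\subset Q$.
\end{lemma}
\begin{proof}
By Pr\'ekopa's theorem,
$s\mapsto\log\int_Q\exp(-(\phi_{a+su}-l)/t)\,d\rho$ is concave. Its second
derivative at $0$ gives
\[
 \min_c\int_Q(\bar u-c)^2w\,d\rho\le\frac t\eps\int_Q\Var_x(u)\,w\,d\rho,
 \qquad w:=e^{-(\phi_a-l)/t}\in[1/e,1].
\]
Hence $\int_Q(\bar u-u_Q)^2d\rho\le et\,\En_Q(u)$. Now add
$\int_Q\Var_x(u)\,d\rho=\eps\,\En_Q(u)$.
\end{proof}

Taking $Q=\Omega$, we obtain
\begin{equation}\label{gap}
 \sum_ip_i(u_i-\ip{p,u})^2\lesssim\En(u).
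\end{equation}
The same bound holds with a $p$-median of $u$ in place of $\ip{p,u}$.

\subsubsection{Green functions}
Let $G_j$ solve $LG_j=e_j-p$ with $\ip{p,G_j}=0$, where $e_j$ is the $j$th
unit vector. Then $G_j(i)=\En(G_i,G_j)=G_i(j)$. By \eqref{gap},
$\En(G_j)=G_j(j)\lesssim(\En(G_j)/p_j)^{1/2}$. It follows that
$|G_j(i)|\lesssim(p_ip_j)^{-1/2}\le n^{12d+7}$. If $\chi$ is nondecreasing and
$1$-Lipschitz, then
\begin{equation}\label{trunc}
 \En(\chi(G_j))\le\En(\chi(G_j),G_j)=\ip{e_j-p,\chi(G_j)}
 \le\sup\chi-\inf\chi .
\end{equation}

Let $\clip_h(s):=\max(-h,\min(s,h))$, and let $b$ be a $p$-median of $G_j$.
Applying \eqref{gap} and \eqref{trunc} to $\clip_h(G_j-b)$ gives
$p\{|G_j-b|>h\}\lesssim1/h$. Integration in $h$ gives
$\ip{p,|G_j-b|}\lesssim\Lambda$, and hence $|b|\lesssim\Lambda$. We can therefore
fix $h_0=C\Lambda$ so that
\begin{equation}\label{L1}
 \ip{p,|G_j|}\le h_0/4\qquad\text{for all }j .
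\end{equation}
Put $\chi_h:=\clip_{2h}-\clip_h$. For a set $H=\{h_0,2h_0,4h_0,\dots\}$ with
$O(\Lambda)$ elements,
\begin{equation}\label{layers}
 G_j=\clip_{h_0}(G_j)+\sum_{h\in H}\chi_h(G_j),\qquad
 \En(\chi_h(G_j))\le2h .
\end{equation}

\subsubsection{Putting the pieces together}
\begin{lemma}\label{l:level}
Let $h\in H$ and $\tau:=\max(\delta,n\delta^2/h)$. There is a set
$X_h\subset\Omega$ with $\rho(X_h)\lesssim\Lambda^4n\delta^2/h$ such that, for
every $i$,
\[
 \int_{\Omega\setminus X_h}\ \sum_{j:|G_i(j)|>h}\sigma_j\,d\rho
 \lesssim\frac{\Lambda\tau}h .
\]
\end{lemma}
\begin{proof}
If $\tau\ge1$, take $X_h$ empty and use \eqref{L1}. Assume now that
$\tau<1$. If $d>3$ and $k<n^{(d-1)/(d+1)}$, put $t_*:=k^{-2/(d-1)}$.
Otherwise put $t_*:=\delta$. From the definition of $\delta$,
\begin{equation}\label{tstar}
 \delta\le t_*\le1,\qquad t_*^{3-\bar d}=n^2\delta^4,\qquad
 kt_*=n\delta^2\ \text{ if }t_*>\delta .
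\end{equation}
Let $\bar\tau:=\max(\tau,t_*)$. We use the scales
$t=\bar\tau,2\bar\tau,4\bar\tau,\dots$, up to the first one that is at least
$1$. There are $O(\Lambda)$ of them.

Lemma~\ref{l:mac} provides convex sets $N_t(x)$ and $Q_t(x)$. Call $x$
\emph{$K$-regular} if $|N_t(x)|\ge K\Lambda^2t/h$ at all these scales. Here
$K$ is a large constant, fixed below. Let $X'$ be the set of points that
are not $4^dK$-regular. By Lemma~\ref{l:mac}(iv) and Markov's inequality,
\[
 \rho(X')\lesssim\sum_t\frac{\Lambda^4t^{2-d}}{h^2}
 \lesssim\frac{\Lambda^4\bar\tau^{2-\bar d}}{h^2}
 \le\frac{\Lambda^4\bar\tau^{3-\bar d}}{hn\delta^2}
 \le\frac{\Lambda^4n\delta^2}h .
\]
The last two steps use $1/h\le\bar\tau/(n\delta^2)$ and \eqref{tstar}.

Fix $i$. Put $u:=\min(|G_i|,h)$ and $s:=\sum_{j:|G_i(j)|>h}\sigma_j$. By
\eqref{trunc} and \eqref{L1}, $\En(u)\le2h$ and $u_\Omega\le h/4$. Let $x$ be
$K$-regular, and apply Lemma~\ref{l:poin} to consecutive members of the
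chain
\[
 Q_{\bar\tau}(x)\subset Q_{2\bar\tau}(x)\subset\dots\subset\Omega .
\]
At each step the average of $\bar u$ changes by at most
$C(th/|N_t(x)|)^{1/2}\le Ch/(\sqrt K\Lambda)$. For large $K$ we get
\begin{equation}\label{avg}
 u_{Q_{\bar\tau}(x)}\le3h/8 .
\end{equation}

\emph{Case 1: $\tau\ge t_*$.} Take $X_h:=X'$. Since $u_j=h$ for the indices
that appear in $s$, Lemma~\ref{l:poin} and \eqref{avg} give
\[
 \int_{Q_\tau(x)}s\,d\rho\le16\tau h^{-2}\,\En_{Q_\tau(x)}(u)
\]
for every $K$-regular $x$. Divide by $|N_\tau(x)|$ and integrate over these
$x$. By Lemma~\ref{l:mac}(iii), the right side is
$\lesssim\tau h^{-2}\En(u)\lesssim\tau/h$. If $x'\notin X'$, every point of
$Q_\tau(x')$ is $K$-regular, by Lemma~\ref{l:mac}(ii). So, by
Lemma~\ref{l:mac}(iii) again, the left side is
$\gtrsim\int_{\Omega\setminus X'}s\,d\rho$.

\emph{Case 2: $\tau<t_*$.} Here $k<n$. Merging equal $y_j$, we can write
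$\phi_a=\eps\log\sum_be^{l_b/\eps}$ with at most $k$ affine functions $l_b$ of
distinct slopes. Let $P_b$ be the convex part of $\Omega$ on which $l_b$ is
the largest of these. Then $\phi_a\ge l_b$ everywhere, and
$\phi_a-l_b\le\eps\Lambda$ on $P_b$. Let $X_h$ be the union of $X'$ and of
those $P_b$ with $\rho(P_b)<K\Lambda^2t_*/h$. By \eqref{tstar}, these pieces
have total measure at most $K\Lambda^2n\delta^2/h$.

Suppose that $x\in P_b\setminus X_h$. The convex set
$\Omega\cap\{\phi_a-l_b\le3\Lambda t_*\}$ contains $P_b$. It also contains
$Q_{t_*}(x)$, by the definition of $N_{t_*}(x)$. Lemma~\ref{l:poin} on this
set shows that $|u_{P_b}-u_{Q_{t_*}(x)}|\le h/8$ if $K$ is large. Thus
$u_{P_b}\le h/2$, and Lemma~\ref{l:poin} on $P_b$ gives
\[
 \int_{P_b}s\,d\rho\le16\eps\Lambda h^{-2}\,\En_{P_b}(u).
\]
Sum over the pieces not contained in $X_h$, and use $\eps\le\tau$.
\end{proof}

\subsubsection{Completion of the proof}
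Call $j$ \emph{$h$-bad} if $\int_{X_h}\sigma_j\,d\rho>p_j/2$. Put
\[
 v'':=\sum_{h\in H}\ \sum_{j\ h\text{-bad}}q_j\,\chi_h(G_j),\qquad
 v':=\sum_jq_jG_j-v''.
\]
Then $L(v'+v'')=q$. The hypothesis on $q$ extends, coordinate by coordinate,
to vectors $f_j$ in a Euclidean space. The $h$-bad indices have total mass
at most $2\rho(X_h)$. So the $h$th term of $v''$ has expected energy at most
\[
 8\sum_{j\ h\text{-bad}}p_j^2\cdot2h\le\frac{32h\rho(X_h)}n
 \lesssim\Lambda^4\delta^2 .
\]
The triangle inequality gives the bound for $v''$.

Next fix $i$ and expand $v'(i)$ by \eqref{layers}. The term with
$\clip_{h_0}$ has standard deviation $\lesssim h_0/\sqrt n\lesssim\Lambda\delta$.
The $h$th term involves only indices $j$ that are not $h$-bad and satisfy
$|G_i(j)|>h$. By Lemma~\ref{l:level}, their total mass is
$M\lesssim\Lambda\tau/h$, and over them $\sum p_j^2\le\min(M/n,M^2)$. The
standard deviation of this term is therefo\[
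 \lesssim\Lambda\min\big(\sqrt{h\tau/n},\,\tau\big)\le\Lambda\delta .
\]
Hence each $v'(i)$ is centered Gaussian with standard deviation
$\lesssim\Lambda^2\delta$. Since $\log N\lesssim\Lambda$, the bound for $v'$
follows.\qed

\subsection{Proof of Theorem~\ref{t:third}}
The function $\log\sigma_i$ is jointly concave in $(x,a)$. By Pr\'ekopa's
theorem, $p_i$ is log-concave in $a$. In other words, the bilinear form
\[
 \Bc_i(u,v):=\frac{(Lu)_i(Lv)_i}{p_i}-p_i''(u,v)
\]
is positive semidefinite. It also satisfies
\begin{equation}\label{B}
 \sum_i\Bc_i(u,u)=\sum_i\frac{(Lu)_i^2}{p_i},\qquad
 \Bc_i(v,v)\le\frac{p_i\|v\|_\infty^2}{\eps^2}.
\end{equation}
The identity holds because $\sum_ip_i\equiv1$. The inequality follows from
\eqref{p2} and the bound
$(Lv)_i^2/p_i\le\eps^{-2}\int\sigma_i(v_i-\bar v)^2d\rho$.

To use the identity, we split $g$ into localized parts. A \emph{block} is a
pair $(z,U)$, where $z\ge0$ is a vector vanishing outside the index set $U$,
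such that
\[
 \|Lz\|_1\le2,\qquad p(U)\sum_i\frac{(Lz)_i^2}{p_i}\le4,
\]
and either $p(U)\le1/2$ or $U=\{1,\dots,N\}$. By \eqref{B} and the
Cauchy--Schwarz inequality, every block satisfies
\begin{equation}\label{sqrtB}
 \sum_{i\in U}\sqrt{p_i\Bc_i(z,z)}\le2 .
\end{equation}

\begin{lemma}\label{l:block}
For $x\in\Omega$ we have $\sigma_i(x)\lesssim\eps^{-d}p_i$. Moreover,
$\sigma(x)-p$ is the sum of $Lz$ over $O(\log(1/\eps))$ blocks.
\end{lemma}
\begin{proof}
The first claim holds because $\log\sigma_i$ is $(2/\eps)$-Lipschitz and
$\rho(x+\eps\Ball)\gtrsim\eps^d$.

Let $\lambda\ge2$ and let $\omega\le2\lambda p$ be a probability vector.
Minimize $\frac12\En(z)-\ip{\omega-\lambda p,z}$ over $z\ge0$. A minimizer
exists because $\lambda>1$. Put $U:=\{z>0\}$ and $\omega':=\omega-Lz$. The
optimality conditions say that $\omega'\le\lambda p$, with equality on $U$.
Outside $U$ we have $Lz\le0$, so $\omega'\ge0$. Thus $\omega'$ is a
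probability vector and $p(U)\le1/\lambda$. Also $\|Lz\|_1\le2$ and
$|Lz|\le2\lambda p$, so $(z,U)$ is a block.

Start from $\omega=\sigma(x)$ and repeat, halving $\lambda$ each time, until
$\omega\le2p$. A nonnegative solution of $Lz=\omega-p$, with
$U=\{1,\dots,N\}$, is then the last block.
\end{proof}

Let $(z,U)$ be a block. For $i\in U$, the inequality in \eqref{B} and the
bound $|(Lv)_i|\le2p_i\|v\|_\infty/\eps$ give
\[
 |p_i''(z,v)|\le\Big(2|(Lz)_i|+\sqrt{p_i\Bc_i(z,z)}\Big)
 \frac{\|v\|_\infty}\eps .
\]
For $i\notin U$ we have $z_i=0$, and so
\begin{equation}\label{out}
 \int\sigma_i\,\bar z\,d\rho=\eps\,|(Lz)_i| .
\end{equation}
Since $z\ge0$, the bracket in \eqref{p2} is then at most
$4\bar z\|v\|_\infty$ in absolute value. Hence
$|p_i''(z,v)|\le4|(Lz)_i|\,\|v\|_\infty/\eps$. Summing over $i$ and using
\eqref{sqrtB}, we get $|F'''(z,v,u)|\le10\|u\|_\infty\|v\|_\infty/\eps$. Up to
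a constant vector, which does not affect $F'''$, $g$ is the sum of the
blocks of Lemma~\ref{l:block}.\qed

\section{Proof of the Risk Bound}\label{s:proof}
We now prove Theorem~\ref{t:main}. Since $\ell^2\le4$, we may assume that $n$
is large. Put $\eps:=\delta(n,k)$. We need two results from the literature.
By \citet{DM}, for all $\nu',\nu''\in\Ps_\infty$,
\begin{equation}\label{crude}
 \ell(T_{\nu'},T_{\nu''})\lesssim W_1^{1/6}(\nu',\nu'').
\end{equation}
By \citet{FG}, $\E W_1(\nu_M,\nu)\lesssim M^{-1/(2d)}$ for samples of size
$M$. These serve only to dispose of polynomially small errors. We also use
Theorem~\ref{t:ent}, whose proof does not depend on this section.

\subsection{The risk is a bias}
Write $T:=T_\nu$, and define
\[
 \Psi(f):=\int\nabla f\cdot T\,d\rho,\qquad \Phi(\nu'):=\Psi(\phi_{\nu'}).
\]
We have $\E\int|\hat T|^2d\rho=\int|y|^2d\nu=\int|T|^2d\rho$. Therefore
\begin{equation}\label{bias}
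 \E\,\ell^2(\hat T,T)=2\big(\Phi(\nu)-\E\Phi(\nu_n)\big).
\end{equation}
By Lemma~\ref{l:bv}, $\Psi(f)=\int f\,d\mu$ for a signed measure $\mu$ on
$\Omega$ with $\mu(\Omega)=0$ and total variation $\lesssim1$. So
Theorem~\ref{t:ent} shows that the smooth function
$\Phi_\eps(p):=\Psi(\phi_{a(p)})$ satisfies
\begin{equation}\label{smooth}
 |\Phi_\eps(p)-\Phi(\nu_p)|\lesssim\Lambda^2\delta .
\end{equation}

\subsection{The second derivative}
\begin{lemma}\label{l:second}
Under the hypotheses of Theorem~\ref{t:resp},
$\E|\Phi_\eps''(q,q)|\lesssim\Lambda^8\delta$.
\end{lemma}
\begin{proof}
Let $\zeta$ solve $L\zeta=\int(\sigma(x)-p)\,d\mu(x)$ with $\ip{p,\zeta}=0$.
Then $\En(\zeta,u)=\Psi(\bar u)$ for all $u$. We have
$\nabla\bar u=\Cov_x(y,u)/\eps$ and $\Delta\phi_a=\tr\Cov_x(y)/\eps$. So
\[
 |\Psi(\bar u)|^2\le\En(u)\int\Delta\phi_a\,d\rho\lesssim\En(u)
\]
by Lemma~\ref{l:bv}. Taking $u=\zeta$ gives $\En(\zeta)\lesssim1$. Also
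$\zeta_j=\En(\zeta,G_j)=\Psi(\bar G_j)$, so Lemma~\ref{l:per} gives
$\|\zeta\|_\infty\lesssim\Lambda^2$.

Along the line $p+sq$, the first two derivatives $v,b$ of $a$ satisfy $Lv=q$
and $Lb=-p''(v,v)$. The second derivative of $\phi_a$ is
$\bar b+\Var_x(v)/\eps$. Hence $\Phi_\eps''(q,q)=J(v,v)$, where
\[
 J(u,v):=\frac{\Psi(\Cov_x(u,v))}\eps-F'''(\zeta,u,v)
 =\frac1{\eps^2}\int\kappa_x(w^x,u,v)\,d\rho
\]
and $w^x_i:=y_i\cdot T(x)-\zeta_i$. The first expression for $J$ and
Theorem~\ref{t:third} give
\[
 |J(u,v)|\lesssim\eps^{-1}\Lambda\,\|u\|_\infty\|v\|_\infty .
\]
We have $\int\Var_x(w^x)\,d\rho\lesssim\eps$ and
$\|w^x\|_\infty\lesssim\Lambda^2$. In the second expression, bound one factor
by its supremum and apply Cauchy--Schwarz to the other two. This gives
\[
 |J(u,v)|\lesssim\eps^{-1}\|u\|_\infty\En(v)^{1/2},\qquad
 |J(v,v)|\lesssim\eps^{-1}\Lambda^2\En(v).
\]
Apply these three bounds to $J(v',v')$, $J(v',v'')$ and $J(v'',v'')$
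respectively, and use Theorem~\ref{t:resp}.
\end{proof}

\subsection{Halving the sample}
We claim that, for $n\le M\le n^{12d}$,
\begin{equation}\label{half}
 |\E\Phi(\nu_M)-\E\Phi(\nu_{2M})|\lesssim\Lambda^9\delta .
\end{equation}
Condition on a sample $y_1,\dots,y_{2M}$ from $\nu$. Let $W_1,\dots,W_M$ be
independent Brownian motions, independent of the sample. Let $\xi_j$ solve
$d\xi_j=(1-\xi_j^2)\,dW_j$ with $\xi_j(0)=0$, and stop it when
$1-|\xi_j|=n^{-6}$. Define
\[
 p_{2j-1}:=\frac{1+\xi_j}{2M},\qquad p_{2j}:=\frac{1-\xi_j}{2M}.
\]
These weights satisfy \eqref{std} at all times. We have
$dp=\sum_jq^{(j)}dW_j$, where $q^{(j)}$ is supported on $\{2j-1,2j\}$, sums to
zero, and satisfies $|q^{(j)}_i|\le2p_i$. For independent standard normal
$Z_j$, the vector $q=\sum_jZ_jq^{(j)}$ therefore meets the hypotheses of
Theorem~\ref{t:resp}. Moreover
$\sum_j\Phi_\eps''(q^{(j)},q^{(j)})=\E_Z\Phi_\eps''(q,q)$. It\^o's formula and
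Lemma~\ref{l:second} give, for $s_0:=12\log n$,
\[
 |\E\Phi_\eps(p(s_0))-\Phi_\eps(p(0))|\lesssim\Lambda^9\delta .
\]

Until $\xi_j$ is stopped, $e^{s/2}(1-\xi_j(s)^2)^{1/2}$ is a positive local
martingale. Hence $\E(1-|\xi_j(s_0)|)\le n^{-6}+e^{-s_0/2}=2n^{-6}$. Replace
each $\xi_j(s_0)$ by its sign. This keeps one observation from each pair,
chosen independently of the sample, so the resulting measure is distributed
as $\nu_M$. By \eqref{crude}, the replacement changes $\E\Phi$ by $O(1/n)$.
Together with \eqref{smooth}, this proves \eqref{half}.

Sum \eqref{half} over $M=n,2n,4n,\dots$ until the sample size first exceeds
$n^{12d}$. There are $O(\Lambda)$ terms. At the final size $M'$,
\eqref{crude} gives $|\E\Phi(\nu_{M'})-\Phi(\nu)|\lesssim1/n$. The theorem now
follows from \eqref{bias}.\qed

\section{Least Favorable Potentials}\label{s:lower}
We now show that both terms of $\delta(n,k)$ are necessary. As in
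\citet{GS}, we perturb a convex function by taking its maximum with affine
functions.

\begin{thm}[Lower bound]\label{t:lower}
For all $n\ge1$ and $2\le k\le\infty$,
\[
 \inf_{\tilde T}\sup_{\nu\in\Ps_k}\E_\nu\,\ell^2(\tilde T,T_\nu)
 \gtrsim\delta(n,k),
\]
where the infimum is over all estimators based on $Y_1,\dots,Y_n$.
\end{thm}

We use Assouad's lemma \citep[Section 2.7]{Tsy} in the following form. Let
$R_j$, $j\in I$, be disjoint sets, and let $\nu^s$, $s\in\{0,1\}^I$, be
targets. Suppose that on $R_j$ the map $T_{\nu^s}$ depends only on $s_j$, and
that its two values there are everywhere at least $1/2$ apart. Suppose also
that $\chi^2(\nu^s,\nu^{s'})\le1/n$ whenever $s,s'$ differ in one coordinate.
Then the minimax risk is $\gtrsim\sum_j\rho(R_j)$.

\begin{proof}
Translating $\Omega$ does not change the problem. So assume that
$[-2b,2b]^d\subset\Omega$ for some $0<b\le d^{-1/2}$. The potentials $|x_d|$
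and $|x_d-cn^{-1/2}|$, with $c$ small, give the known bound $n^{-1/2}$
\citep{PDN}. This settles the cases where $d\le3$, or where $n$ or $k$ is
bounded.

Let $d\ge4$, $0<h\le b/4$ and $0<\gamma\le1$. Write $x=(x',x_d)$. For $g$ in
the grid $\Gamma:=h\mathbb Z^{d-1}\cap[-b,b]^{d-1}$, put
$l_g(x):=g\cdot x'-|g|^2/2$. Let $I:=3h\mathbb Z^{d-1}\cap[-b+h,b-h]^{d-1}$.
Define
\[
 \phi^\circ:=\max_{g\in\Gamma}l_g+|x_d|,\qquad
 \phi^s:=\frac12\max\Big(\phi^\circ,\
 \max_{g\in I}\big[l_g+(1+\gamma s_g)h^2/4\big]\Big).
\]
Let $\nu^s$ be the image of $\rho$ under $\nabla\phi^s$. It is supported on
$O(h^{1-d})$ points of $\Ball$.

For $g\in I$ and $0<t\le h^2/2$, consider $K_g(t):=\{l_g+t\ge\phi^\circ\}$.
Comparing $g$ with its grid neighbors shows that
\[
 \big(g+[-\tfrac h2,\tfrac h2]^{d-1}\big)\times[-t,t]\ \subset\ K_g(t)\
 \subset\ \big(g+[-h,h]^{d-1}\big)\times[-t,t].
\]
In particular these sets are disjoint for different $g\in I$. Changing $s_g$
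changes $\nabla\phi^s$ only on
$R_g:=K_g((1+\gamma)h^2/4)\setminus K_g(h^2/4)$, and there it changes the
last coordinate by $1/2$. A vertical line meets $R_g$ in length at most
$\gamma h^2/2$, with equality over the inner cube. So
$\rho(R_g)\asymp\gamma h^{d+1}$.

The change moves this mass among $O(1)$ atoms, each of which has mass
$\gtrsim h^{d+1}$. The $\chi^2$ distance is therefore
$\lesssim\gamma^2h^{d+1}$. Choose
\[
 h:=\max\big(n^{-1/(d+1)},\,Ck^{-1/(d-1)}\big),\qquad
 \gamma:=c\,(nh^{d+1})^{-1/2},
\]
with $C$ large and $c$ small. Then $\nu^s\in\Ps_k$, and Assouad's lemma gives
the lower bound
$|I|\gamma h^{d+1}\asymp n^{-1/2}h^{(3-d)/2}\asymp\delta(n,k)$.
\end{proof}

\section{Entropic Regularization}\label{s:ent}
In practice $\hat T$ is often replaced by the gradient $\hat T_\eps$ of the
entropic potential of $\nu_n$ \citep{PN}. For discrete targets,
\citet{Del} bounds the effect of regularization with constants that depend
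on the atoms. The next bound does not depend on them.

\begin{thm}\label{t:ent}
Let $\nu'\in\Ps_\infty$ be finitely supported. For $0<\eps\le1/2$, its entropic
potential $\phi^\eps$ satisfies
\[
 \min_{c\in\R}\ \sup_\Omega|\phi^\eps-\phi_{\nu'}-c|
 \lesssim\eps\log^2(1/\eps).
\]
\end{thm}

By Lemma~\ref{l:bv}, this gives
$\ell^2(\hat T_\eps,\hat T)\lesssim\eps\log^2(1/\eps)$. Hence
Theorem~\ref{t:main} also holds for $\hat T_\eps$ whenever
$\eps\le\min(\delta,1/2)$.

\begin{proof}
Let $p$ be the vector of weights of $\nu'$. Write
$a_i(p)=\eps\log p_i-\psi_i$, normalized by $\ip{p,\psi}=0$. A dot denotes the
derivative in $\eps$ with $p$ fixed. It suffices to prove that
\begin{equation}\label{dot}
 |\dot\phi^\eps|\lesssim\log^2(1/\eps)\qquad\text{on }\Omega .
\end{equation}
Indeed, $\phi^\eps$ then converges uniformly on $\Omega$ as $\eps\to0$, at the
stated rate. The limit is a potential for $\nu'$, because $F(a)-\ip{p,a}$
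converges uniformly to the Kantorovich dual functional.

Let $(X,I)$ have law $\sigma_i(x)\,d\rho(x)$. Let $\E_i$, $\Var_i$ and $\Cov_i$
refer to the conditional law of $X$ given $I=i$. Put
\[
 \theta_i:=\log(\sigma_i/p_i)=(x\cdot y_i-\psi_i-\phi^\eps)/\eps .
\]
By Lemma~\ref{l:block}, $\theta_i\le A:=C\log(1/\eps)$, where we take $C\ge2$.
The quantities $\E_i\theta_i$ and $\sum_i\sigma_i\theta_i$ are relative
entropies, so they lie in $[0,A]$.

Differentiate the identities $\sum_ip_ie^{\theta_i}=1$ and
$\int e^{\theta_i}d\rho=1$. This shows that
\[
 -\eps\dot\theta_I(X)=\dot\psi_I+\dot\phi^\eps(X)+\theta_I(X)
\]
has mean zero given $X$, and also given $I$. Conditioning on $X=x$ gives
$|\dot\phi^\eps(x)|\le A+|\ip{\sigma(x)-p,\dot\psi}|$. By Lemma~\ref{l:block},
it remains to show that $|\En(z,\dot\psi)|\lesssim A$ for each block $(z,U)$.

The two mean-zero properties give
\begin{align*}
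 \eps\,\En(z,\dot\psi)&=\E\big[(z_I-\bar z(X))\dot\psi_I\big]
 =-\E\big[(z_I-\bar z(X))\theta_I(X)\big]\\
 &=-\eps\sum_i(Lz)_i\,\E_i\theta_i+\sum_ip_i\Cov_i(\bar z,\theta_i).
\end{align*}
The first term is at most $2\eps A$ in absolute value. We split the second
sum according to whether $i\in U$.

\emph{Indices in $U$.} For $\beta>0$ and $s\in\R$, put
\[
 V(\beta,s):=\log\Big[\beta^{d+m}\int\sigma_i(x;a+sz/\beta)^\beta\,d\rho(x)\Big].
\]
After the substitution $x\mapsto x/\beta$, the bracket becomes the integral
over $\beta\Omega$ of
\[
 \exp\big(\beta\log\sigma_i(x/\beta;a+sz/\beta)\big)\,
 \big(\beta\,r^{1/m}(x/\beta)\big)^m .
\]
The perspective of a concave function is concave, so this integrand is
log-concave in $(x,\beta,s)$. Hence $V$ is concave. At $(1,0)$,
\[
 V_{ss}=-\frac{\Bc_i(z,z)}{p_i},\qquad
 V_{\beta s}=-\frac{\Cov_i(\bar z,\theta_i)}\eps,\qquad
 V_{\beta\beta}=\Var_i(\theta_i)-(d+m).
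\]
The inequality $V_{\beta s}^2\le V_{ss}V_{\beta\beta}$ gives
\begin{equation}\label{dimBL}
 p_i|\Cov_i(\bar z,\theta_i)|\le\eps\sqrt{(d+m)\,p_i\Bc_i(z,z)} .
\end{equation}
By \eqref{sqrtB}, the sum over $i\in U$ is $\lesssim\eps$.

\emph{Indices outside $U$.} If there are any, then $p(U)\le1/2$. With norms
taken in $L^2(p)$, \eqref{gap} gives
$\|z\|^2\lesssim\En(z)\le\|z\|\,\|Lz/p\|$. Hence
$\ip{p,z}\le p(U)^{1/2}\|z\|\lesssim1$.

Where $\theta_i\ge-A$, we have $|\theta_i-\E_i\theta_i|\le2A$. Where
$\theta_i<-A$, we have
$\sigma_i|\theta_i-\E_i\theta_i|\le2Ae^{-A}p_i\le2A\eps p_i$. By \eqref{out},
\[
 \sum_{i\notin U}p_i|\Cov_i(\bar z,\theta_i)|
 \le2A\eps\|Lz\|_1+2A\eps\ip{p,z}\lesssim A\eps .
\]
This proves \eqref{dot}.
\end{proof}

\appendix
\section{Some auxiliary results}
\begin{lemma}\label{l:bv}
Let $\phi$ be convex and $1$-Lipschitz on $\R^d$. There is a signed measure
$\mu$ on $\Omega$, with $\mu(\Omega)=0$ and total variation $\lesssim1$, such
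that $\int\nabla f\cdot\nabla\phi\,d\rho=\int f\,d\mu$ for all Lipschitz $f$.
If $\phi$ is smooth, then $\int\Delta\phi\,d\rho\lesssim1$.
\end{lemma}
\begin{proof}
The Hessian of $\phi$ is a positive semidefinite measure. By the divergence
theorem, its trace has mass $\lesssim1$ on a ball containing $\Omega$. The
function $r1_\Omega$ is bounded and has convex superlevel sets, so its total
variation is $\lesssim1$ by the coarea formula. Hence the product
$r1_\Omega\nabla\phi$ has total variation $\lesssim1$. Take
$\mu:=-\operatorname{div}(r1_\Omega\nabla\phi)$.
\end{proof}

\begin{lemma}\label{l:mac}
Let $f:=\phi_a+\operatorname{dist}(\cdot,\Omega)$. For $x\in\Omega$ and
$0<t\le2$, put
\begin{align*}
 N_t(x)&:=\{z:f(x+z)+f(x-z)-2f(x)\le t\},\\
 Q_t(x)&:=\Omega\cap\big(x+\tfrac18N_t(x)\big).
\end{align*}
These sets are convex and increase with $t$. Moreover:
\begin{enumerate}
\item[(i)] $0\le\phi_a-l\le t$ on $Q_t(x)$ for some affine $l$, and
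$\rho(Q_t(x))\asymp|N_t(x)|$.
\item[(ii)] If $x'\in Q_t(x)$ and $t'\ge t$, then
$\frac14N_{t'}(x)\subset N_{t'}(x')\subset4N_{t'}(x)$.
\item[(iii)] For $x'\in\Omega$, the integral of
$x\mapsto1\{x'\in Q_t(x)\}/|N_t(x)|$ is $\lesssim1$ over $\Omega$ and
$\gtrsim1$ over $Q_t(x')$.
\item[(iv)] $\int_\Omega|N_t(x)|^{-2}dx\lesssim t^{-d}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $N_t(x)$ is symmetric and contains $(t/4)\Ball$. It satisfies
$N_{2t}(x)\subset2N_t(x)$ and $x+N_t(x)\subset\Omega+t\Ball$. If $l$ supports
$f$ at $x$, then $0\le f-l\le t$ on $x+N_t(x)$.

Suppose that $x_0+r_0\Ball\subset\Omega$. The homothety with center $x_0$ and
ratio $r_0/(r_0+t)$ maps $x+N_t(x)$ into $\Omega$, and moves its points by
$O(t)$. So $|\Omega\cap(x+CN_t(x))|\gtrsim|N_t(x)|$. Shrinking towards $x$,
we get
\begin{equation}\label{vol}
 \big|\Omega\cap\big(x+\tfrac1{32}N_t(x)\big)\big|\gtrsim|N_t(x)| .
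\end{equation}
This proves (i).

If $x'-x$ and $z$ lie in $\frac12N_t(x)$, then $x'\pm z\in x+N_t(x)$, so
$z\in N_{2t}(x')$. Thus $x'-x\in\frac12N_t(x)$ implies
$N_t(x)\subset4N_t(x')$. If $x'\in Q_t(x)$, this gives
$x-x'\in\frac12N_t(x')$, and the roles of $x$ and $x'$ can be exchanged.
Since $Q_t(x)\subset Q_{t'}(x)$, (ii) follows. By (ii), the set of $x$ with
$x'\in Q_t(x)$ lies between $\Omega\cap(x'+\frac1{32}N_t(x'))$ and
$x'+\frac12N_t(x')$. With \eqref{vol}, this gives (iii).

For (iv), let $c_x(y):=f(x)+f^*(y)-x\cdot y\ge0$ and $K_x:=\{c_x\le t\}$. Pick
$y_0$ with $c_x(y_0)=0$. Then
\[
 f(x+z)-f(x)-z\cdot y_0=\sup_y\,[z\cdot(y-y_0)-c_x(y)].
\]
Suppose that $z\cdot(y-y')\le t$ for all $y,y'\in K_x$. By convexity of $c_x$,
points $y\notin K_x$ contribute at most $0$ to the supremum. The same holds
for $-z$, and adding the two bounds gives $z\in N_t(x)$. So $N_t(x)$ contains
$t$ times the polar of $K_x-K_x$. As $N_t(x)$ is bounded, $K_x$ has interior
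points, and John's theorem gives $|N_t(x)|\,|K_x|\gtrsim t^d$.

Consider the probability density $e^{-c_x(y)/t}/Z(x)$, which is supported in
$2\Ball$, and let $\Sigma(x)$ be its covariance. We have $Z(x)\ge|K_x|/e$. The
density is at most $1/Z(x)$, and by Chebyshev's inequality half of its mass
lies in an ellipsoid of volume $O(\sqrt{\det\Sigma(x)})$. So
$\det\Sigma(x)\gtrsim|K_x|^2$. Its mean, as a function of $x$, is the gradient
of a strictly convex function. This map is injective, takes values in
$2\Ball$, and has Jacobian matrix $\Sigma(x)/t$. Hence
$\int|K_x|^2dx\lesssim t^d$, and (iv) follows.
\end{proof}

\begin{lemma}\label{l:per}
Under \eqref{std}, $\int|\nabla\bar G_j|\,d\rho\lesssim\Lambda^2$ for every $j$.
\end{lemma}
\begin{proof}
Define the seminorm
\[
 \Per(u):=\frac1{2\eps}\int\sum_{i,l}\sigma_i\sigma_l\,
 |y_i-y_l|\,|u_i-u_l|\,d\rho .
\]
Then $\int|\nabla\bar u|\,d\rho\le\Per(u)\lesssim\En(u)^{1/2}$. Fix $h\in H$,
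and put $u:=\chi_h(G_j)$ and $w:=\min(|G_j|/h,1)$. If $u_i\ne u_l$, then
$w_i+w_l\ge1$. The Cauchy--Schwarz inequality gives
$\Per(u)^2\le\En(u)S\le2hS$, where
\begin{align*}
 S&:=\frac1\eps\int\sum_{i,l}\sigma_i\sigma_l\,w_i\,|y_i-y_l|^2d\rho\\
 &=2\int\bar w\,\Delta\phi_a\,d\rho
 +\frac1\eps\int\Cov_x(w,|y-\bar y|^2)\,d\rho .
\end{align*}
The last term is at most $4\Per(w)$. For the first, use $r\le c_2$, integrate
by parts, and apply the $W^{1,1}$ trace inequality on $\Omega$. This bounds
it by a constant times $\Per(w)+\ip{p,w}$. By \eqref{L1}, we obtain
$hS\lesssim\Per(G_j)+\Lambda$. Summing in \eqref{layers} gives
\[
 \Per(G_j)\lesssim\Lambda\,(\Per(G_j)+\Lambda)^{1/2},
\]
and hence $\Per(G_j)\lesssim\Lambda^2$.
\end{proof}

\end{document}
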